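# Travelling waves at the speed of sound for the Gross–Pitaevskii equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Finite-energy travelling waves of the Gross–Pitaevskii equation were conjectured to exist only at subsonic speeds. The sonic case has been open in every dimension $N\ge3$. We prove that sonic waves exist in every dimension $N\ge4$, so that the set of speeds in these dimensions is exactly $0<|c|\le\sqrt2$. The existence result holds for general defocusing nonlinearities. It also holds in $\mathbb R^3$ when the quadratic coefficient of the associated KP-I equation vanishes. The main tool is a bound of the energy by the action that is uniform up to the speed of sound.

## 1. Introduction

Travelling waves of $i\Psi_t+\Delta\Psi+F(|\Psi|^2)\Psi=0$ solve
$$
ic\,\partial_1u+\Delta u+F(|u|^2)u=0,\qquad x=(x_1,y)\in\mathbb R\times\mathbb R^{N-1}. \tag{1}
$$
The Gross–Pitaevskii (GP) equation is the case $F(s)=1-s$. Throughout we assume:

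**(F)** $F\in C^\infty([0,\infty),\mathbb R)$, $F(1)=0$, $F'(1)=-1$, and $F$ is nonincreasing for large $s$.

After normalization, this covers the GP, cubic–quintic and saturable models. The speed of sound is $\sqrt2$. Put $V(s)=\int_s^1F$.

A *wave* is a smooth bounded solution of (1) with $\nabla u\in L^2$ and $1-|u|^2\in L^2$. For GP these are all the finite-energy solutions; see [M1]. The energy and action are
$$
E(u)=\int|\nabla u|^2+V(|u|^2),\qquad S_c(u)=E(u)-cP(u),
$$
where the momentum $P$ is defined in Section 2. A *ground state* is a nonconstant wave of least action among the nonconstant waves of its speed.

### Previous results

The first conjecture of the Jones–Putterman–Roberts programme [JR, JPR], as formulated in [M2, §1], asserts that finite-energy travelling waves exist if and only if the speed is subsonic. The following is known.

* **Subsonic speeds.** Mariş [M2] proved existence for every $0<c<\sqrt2$ and $N\ge3$. For planar GP, Bellazzini and Ruiz [BR] obtained almost every subsonic speed, and Gui, Lai, Qin and Wei [GLQW] obtained all of them.
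* **Supersonic speeds.** Gravejat [G1] proved nonexistence for GP. Mariş [M1] extended this to a large class of nonlinearities.
* **The sonic speed.** Gravejat [G2] proved nonexistence for planar GP. For $N\ge3$, nonexistence is known only under additional integrability assumptions at infinity [M1]; see the remark in Section 7. The problem is recorded as open in [BGS] and in the introduction of Ao, Huang, Liu and Wei [AHLW].
* **The transonic limit.** For $N=3$ and $F''(1)\ne3$, Chiron and Mariş [CM, Theorem 6] proved that rescaled ground states converge to KP-I solitary waves as $c\uparrow\sqrt2$, with
$$
E\asymp(2-c^2)^{-1/2},\qquad S_c\asymp(2-c^2)^{1/2}. \tag{2}
$$
They showed that such a description is impossible for $N\ge4$ [CM, Proposition 19]. They did not treat $F''(1)=3$.

### New results

**Theorem 1.** *Let $N\ge4$. The Gross–Pitaevskii equation has a nonconstant, axially symmetric, finite-energy travelling wave $u$ of speed $\sqrt2$, with $u-1\in H^1(\mathbb R^N)$. Consequently, it has a nonconstant finite-energy travelling wave of speed $c$ if and only if $0<|c|\le\sqrt2$.*

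Thus the conjecture fails at the endpoint in every dimension $N\ge4$. More generally, we treat all cases with $N\geq3$ not covered by (2):
$$
\textbf{(I)}\quad N\ge4,\qquad\qquad \textbf{(II)}\quad N=3\ \text{ and }\ F''(1)=3.
$$
Waves are always normalized by a constant phase so that $u\to1$ at infinity.

**Theorem 2.** *Assume (F), and (I) or (II). Then a sonic ground state exists. More precisely, let $c_n\uparrow\sqrt2$ and let $\psi_n$ be ground states of speed $c_n$. After translation and passage to a subsequence, there is a ground state $u_*$ of speed $\sqrt2$ such that*
$$
\|\psi_n-u_*\|_\infty+\|\nabla\psi_n-\nabla u_*\|_2+\big\||\psi_n|^2-|u_*|^2\big\|_2\to0 .
$$

Case (II) contains $F(s)=\frac13(e^{3(1-s)}-1)$. This is the exponential saturation model of nonlinear optics at one particular background intensity; see [CM, §1]. So for general defocusing nonlinearities the conjecture also fails in $\mathbb R^3$.

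Together with (2), Theorem 2 gives a dichotomy for $N\ge3$: *the energy of ground states stays bounded as $c\uparrow\sqrt2$ if and only if (I) or (II) holds.*

Both theorems rest on the following estimate. It assumes no minimality, symmetry, Morse index bound or absence of vortices.

**Theorem 3.** *Assume (F), and (I) or (II). For every $M>0$ there are $c_M\in[1,\sqrt2)$ and $C_M<\infty$ such that every nonconstant wave with $c_M\le c\le\sqrt2$ and $S_c(u)\le M$ satisfies*
$$
\|u\|_\infty+\|\nabla u\|_2+\|1-|u|^2\|_2\le C_M,\qquad \|u-1\|_\infty\ge1/C_M .
$$
*In case (I) one may take $c_M=1$.*

The energy bounds of [BR, GLQW] concern speeds away from $\sqrt2$. By (2), Theorem 3 is false when $N=3$ and $F''(1)\neq3$. That case includes three-dimensional GP, **for which the existence of sonic waves is not decided here**.

### Method

At $c=\sqrt2$ the quadratic part of the action no longer controls $\|1-|u|^2\|_2$. The situation resembles the zero-mass problems of Berestycki–Lions [BeL] and Brezis–Lieb [BrL].

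By adding an exact derivative to the Lagrangian, we show that the action still controls an $L^3$ norm in case (I) and an $L^4$ norm in case (II). We then recover the $L^2$ norm from the fourth-order equation for $1-|u|^2$. That equation and its Fourier kernel were used in [G1, G2, BGS, M1] to prove nonexistence results.

## 2. Identities

From now on $N\ge3$ and $0\le c\le\sqrt2$. Constants $C$ depend only on $N$ and $F$, and constants $C_M$ may also depend on $M$. With $\langle z,w\rangle=\operatorname{Re}(z\bar w)$, write
$$
s=|u|^2,\qquad\eta=1-s,\qquad j=\langle iu,\nabla u\rangle,\qquad e=|\nabla u|+|\eta|,
$$
$$
A(u)=\int|\partial_1u|^2,\qquad B(u)=\int|\nabla_yu|^2 .
$$
Assumption (F) gives $F\le C$, $sF'(s)\le C$ and $V(s)\ge-C(1+s)$.

Let $u$ be a wave. By elliptic estimates, each derivative of $u$ is bounded in terms of $\|u\|_\infty$. By Sobolev's inequality, $u-\omega\in L^{2N/(N-2)}$ for some constant $\omega$. Hence $u\to\omega$ at infinity, and $|\omega|=1$. We normalize $\omega=1$. In particular, $A(u)>0$ and $B(u)>0$ unless $u\equiv1$.

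Fix $\Theta\in C_c^\infty(\mathbb C,\mathbb R)$ with $\Theta(z)=\arg z$ for $|z-1|\le\frac12$, and set
$$
R=j-\nabla(\Theta(u)),\qquad P(u)=-\int R_1 .
$$
Where $|u-1|<\frac12$ we write $u=\sqrt s\,e^{i\theta}$ with $\theta=\Theta(u)$. There $R=-\eta\nabla\theta$, so $R\in L^1\cap L^2$. This $P$ is the momentum used in [M2, CM].

**Lemma 4.** *Every wave satisfies*
$$
A=B+\int V(s),\qquad S_c=\frac{2}{N-1}B, \tag{3}
$$
$$
\big(|\xi|^4+2|\xi|^2-c^2\xi_1^2\big)\,\widehat\eta=\sum_{a,b}\xi_a\xi_b\widehat H_{ab}, \tag{4}
$$
*where $H_{ab}=4\langle\partial_au,\partial_bu\rangle-2\big(sF(s)+V(s)-\eta\big)\delta_{ab}$. Moreover,*
$$
|u(x_0)|^2\le C\int_{|x-x_0|<1}|u|^2\quad\text{for all }x_0,\qquad \|\Delta_yu\|_2^2\le CB. \tag{5}
$$

*Proof.* Identities (3) and (4) are known; we derive them in the form we need. Pairing (1) with $iu$ and with $u$ gives
$$
\operatorname{div}j=\tfrac c2\,\partial_1\eta,\qquad \tfrac12\Delta s=|\nabla u|^2+cj_1-sF(s)\ge-\big(F(s)+\tfrac12\big)s. \tag{6}
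$$
Define
$$
T_{ab}=2\langle\partial_au,\partial_bu\rangle+c\,\delta_{b1}R_a-\delta_{ab}\big(|\nabla u|^2+V(s)+cR_1\big).
$$
Since $\partial_1R_a-\partial_aR_1=2\langle i\partial_1u,\partial_au\rangle$, we have
$$
\sum_b\partial_bT_{ab}=2\langle\partial_au,\Delta u+ic\,\partial_1u+F(s)u\rangle=0.
$$
As $T\in L^1$, testing against $x_a\chi(x/r)$ for a cutoff $\chi$ and letting $r\to\infty$ gives $\int T_{aa}=0$ for each $a$. The case $a=1$ and the sum over $a\ge2$ give (3).

In the identity $\sum\partial_a\partial_bT_{ab}=0$, the terms containing $\Theta$ cancel. Using (6), we obtain
$$
\Delta^2\eta-2\Delta\eta+c^2\partial_1^2\eta=-\sum\partial_a\partial_bH_{ab},
$$
which is (4).

By (6), $\Delta s\ge-Cs$. The local estimate for subsolutions gives the first part of (5).

Finally, $\Delta u\in L^2$, so $w=\partial_au\in H^1$. Differentiating (1) and pairing with $w$ gives
$$
\int|\nabla w|^2=\int c\langle i\partial_1w,w\rangle+F(s)|w|^2+2F'(s)\langle u,w\rangle^2\le\tfrac12\|\nabla w\|_2^2+C\|w\|_2^2 .
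$$
Summing over $a\ge2$ gives the second part of (5). ∎

## 3. Coercivity up to the speed of sound

In Sections 3–5 we assume $1\le c\le\sqrt2$. Let $k=3$ in case (I) and $k=4$ in case (II). Taylor expansion gives
$$
W(\eta):=V(1-\eta)-\frac{\eta^2}{2(1-\eta)}=\frac{F''(1)-3}{6}\,\eta^3+O(\eta^4).
$$
Hence $|W(\eta)|\le C_1|\eta|^k$ where $|u-1|\le\frac14$. On that set define
$$
\zeta=\partial_1\theta-\frac{c\eta}{2s},\qquad D=(\partial_1\eta)^2+\zeta^2+(2-c^2)\eta^2+|\eta|^k .
$$
There we also have
$$
|\partial_1u|^2\le C\big((\partial_1\eta)^2+\zeta^2+\eta^2\big). \tag{7}
$$

**Lemma 5.** *There is $\delta=\delta(N,F)\in(0,\frac14)$ such that, with $\Omega=\{|u-1|\le\delta\}$, every wave satisfies*
$$
(N-3)B+\int_\Omega D+\int_{\Omega^c}|\partial_1u|^2\le C\int_{\Omega^c}|u-1|^2+C\int_\Omega|u-1|^6 . \tag{8}
$$
*In case (II) the last integral can be omitted.*

*Proof.* Let $\ell=|\partial_1u|^2+V(s)+cR_1$. By (3),
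$$
\int\ell=S_c-B=-\frac{N-3}{N-1}B. \tag{9}
$$
Where $|u-1|<\frac14$ we have $\frac12\le s\le2$. Completing the square there gives
$$
\ell=\frac{(\partial_1\eta)^2}{4s}+s\zeta^2+\frac{(2-c^2)\eta^2}{4s}+W(\eta).
$$
The term $W$ need not be nonnegative. We compensate for it with the exact derivative
$$
\partial_1\big(\theta|\eta|^{k-2}\eta\big)=\frac c{2s}|\eta|^k+\zeta|\eta|^{k-2}\eta+(k-1)\theta|\eta|^{k-2}\partial_1\eta .
$$
Put $\lambda=4(C_1+1)$. Choose $\Phi\in C_c^1(\mathbb C,\mathbb R)$ such that $\Phi(u)=\lambda\theta|\eta|^{k-2}\eta$ for $|u-1|\le\frac14$. Near infinity, $|\partial_1(\Phi(u))|\le C|\eta||\nabla u|$, which is integrable, and $\Phi(u)\to0$. Therefore $\int\partial_1(\Phi(u))=0$.

On $\Omega$, since $c/(2s)\ge\frac14$,
$$
\begin{aligned}
\ell+\partial_1(\Phi(u))&\ge\tfrac18(\partial_1\eta)^2+\tfrac12\zeta^2+\tfrac18(2-c^2)\eta^2+|\eta|^k-\lambda|\zeta||\eta|^{k-1}-3\lambda|\theta||\eta|^{k-2}|\partial_1\eta|\\
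&\ge\tfrac1{16}(\partial_1\eta)^2+\tfrac14\zeta^2+\tfrac18(2-c^2)\eta^2+|\eta|^k-\lambda^2|\eta|^{2k-2}-36\lambda^2\theta^2|\eta|^{2k-4}.
\end{aligned}
$$
Here $|\eta|\le3\delta$ and $|\theta|\le2|u-1|\le2\delta$. For small $\delta$, the first subtracted term is at most $\frac14|\eta|^k$. If $k=4$, so is the second. If $k=3$, Young's inequality bounds the second by $\frac14|\eta|^3+C\theta^6$. Thus on $\Omega$,
$$
\ell+\partial_1(\Phi(u))\ge\tfrac1{16}D-C|u-1|^6,
$$
and the last term is absent when $k=4$.

On $\Omega^c$,
$$
\ell+\partial_1(\Phi(u))\ge|\partial_1u|^2-C(1+|u|)|\partial_1u|-C(1+|u|^2)\ge\tfrac12|\partial_1u|^2-C|u-1|^2 .
$$
Integrating both inequalities and using (9) proves the lemma. ∎

## 4. The action controls the $L^k$ norm

**Proposition 6.** *For every $M$ there is $c_M\in[1,\sqrt2)$, equal to $1$ in case (I), such that every nonconstant wave with $c_M\le c\le\sqrt2$ and $S_c(u)\le M$ satisfies*
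$$
\|u\|_\infty+\|e\|_\infty+\|e\|_k\le C_M,\qquad\|u-1\|_\infty\ge1/C_M .
$$
*In case (II), also $|\Omega^c|+\int_\Omega D\le C_M$.*

In both cases $B\le C_M$ by (3).

### Proof in case (I)

Apply Hardy's inequality in $y\in\mathbb R^{N-1}$ to the compactly supported function $(|u-1|-\varepsilon)_+$, and let $\varepsilon\to0$. This gives
$$
\int\frac{|u-1|^2}{|y-y_0|^2}\,dx\le CB\qquad\text{for every }y_0.
$$
By (5), $\|u\|_\infty\le C_M$. Hence $\|e\|_\infty\le C_M$.

Let $Z=\int|\partial_1u|^3+|\eta|^3$, which is finite. On $\Omega$ its integrand is at most $C_MD$, by (7). On $\Omega^c$, both this integrand and $|u-1|^2$ are at most $C_M|u-1|^6$. Lemma 5 therefore gives
$$
B+Z\le C_M\int|u-1|^6 .
$$

We use Troisi's anisotropic Sobolev inequality [T] with exponents $(3,2,\dots,2)$. For compactly supported Lipschitz $\varphi$, it states that
$$
\|\varphi\|_r\le C\|\partial_1\varphi\|_3^{1/N}\|\nabla_y\varphi\|_2^{(N-1)/N},\qquad r=\frac{N}{\frac13+\frac{N-1}2-1}=\frac{6N}{3N-7}.
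$$
Since $N\ge4$, we have $r<6$. Applying the inequality to $(|u-1|-\varepsilon)_+$ and letting $\varepsilon\to0$ yields
$$
B+Z\le C_M\,\|u-1\|_\infty^{6-r}\;Z^{\frac2{3N-7}}\;B^{\frac{3N-3}{3N-7}}. \tag{10}
$$
The exponent of $Z$ is less than $1$, so $Z\le C_M$. Also $\int|\nabla_yu|^3\le C_MB$. Hence $\|e\|_3\le C_M$.

The exponent of $B$ in (10) exceeds $1$, so now $B\le C_M\|u-1\|_\infty^{6-r}B$. Since $B>0$, the lower bound on $\|u-1\|_\infty$ follows. ∎

### Proof in case (II)

If $\Omega=\mathbb R^3$, Lemma 5 gives $D\equiv0$. Then $\partial_1u\equiv0$ and $u\equiv1$. Hence $\|u-1\|_\infty>\delta$, and the bounded open set
$$
Y=\Big\{y\in\mathbb R^2:\ \sup_{x_1}|u(x_1,y)-1|>\delta/2\Big\}
$$
is nonempty. The main task is to bound $|Y|$.

**Step 1: estimates in terms of $|Y|$.** For each $x_1$, the function $(|u-1|-\delta/2)_+$ vanishes outside $Y$. The planar Faber–Krahn inequality gives
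$$
\int_{\Omega^c}|u-1|^2\le4\int(|u-1|-\delta/2)_+^2\le C|Y|B .
$$
By (7), $\min(|\partial_1u|^2,|\partial_1u|^4)\le CD$ on $\Omega$. Lemma 5 then gives
$$
\int_{\Omega^c}|u-1|^2+\int_\Omega D+\int\min\big(|\partial_1u|^2,|\partial_1u|^4\big)\le C_M|Y|. \tag{11}
$$

Let $\varphi=\min(|u-1|,1)$ and $X=\int\varphi^{12}$. Since $u-1\in L^6$, $X$ is finite. Put
$$
g(y)=\sup_{x_1}\varphi^5,\qquad h(y)=\int\varphi^7\,dx_1.
$$
Then $g^2\le10\int\varphi^9|\partial_1u|\,dx_1$. The planar Sobolev inequality gives $\|h\|_2\le C\|\nabla h\|_1\le C(XB)^{1/2}$. Since $X\le\|g\|_2\|h\|_2$, we obtain
$$
X\le CB\int\varphi^9|\partial_1u| .
$$
For each $\varepsilon>0$, Young's inequality and $\varphi\le1$ give
$$
\varphi^9|\partial_1u|\le\varepsilon\varphi^{12}+C_\varepsilon\min(|\partial_1u|^2,|\partial_1u|^4).
$$
Taking $\varepsilon$ small in terms of $M$ and using (11), we get $X\le C_M|Y|$.

By this bound, (5) and Chebyshev's inequality, some $y\in Y$ satisfies
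$$
\int\varphi^{12}(x_1,y)\,dx_1\le C_M,\qquad\int|\Delta_yu(x_1,y)|^2\,dx_1\le\frac{C_M}{|Y|}. \tag{12}
$$

**Step 2: $|Y|\le C_M$ when $c$ is close enough to $\sqrt2$.** We regard (1) on a line as an ODE with error $\Delta_yu$, a device also used in [GLQW].

If the claim fails, there are waves $u_n$ of action at most $M$ with $c_n\to\sqrt2$ and $|Y_n|\to\infty$. Choose $y_n$ as in (12). Let $t_n$ be the smallest number with $|u_n(t_n,y_n)-1|=\delta/2$, and set
$$
U_n(t)=u_n(t_n+t,y_n),\qquad t\le0.
$$
Then $|U_n-1|\le\delta/2$, and
$$
U_n''+ic_nU_n'+F(|U_n|^2)U_n\to0\quad\text{in }L^2(-\infty,0).
$$
So $U_n$ is bounded in $H^2(-T,0)$ for every $T$. A subsequence converges locally in $C^1$ to a solution $U$ of $U''+i\sqrt2\,U'+F(|U|^2)U=0$ on $(-\infty,0]$, with
$$
|U-1|\le\delta/2,\qquad|U(0)-1|=\delta/2,\qquad\int_{-\infty}^0|U-1|^{12}<\infty .
$$
The equation shows that $U'$ and $U''$ are bounded. Hence $U\to1$ and $U'\to0$ at $-\infty$.

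Write $U=\sqrt s\,e^{i\theta}$ and $\eta=1-s$. The first integrals $s\theta'-\eta/\sqrt2$ and $|U'|^2-V(s)$ vanish at $-\infty$. Therefore
$$
\theta'=\frac{\eta}{\sqrt2\,s},\qquad(\eta')^2=4sW(\eta)\le C\eta^4 .
$$
If $\eta$ has a zero, Gronwall's inequality gives $\eta\equiv0$. Then $U\equiv1$, a contradiction.

Otherwise $|(1/\eta)'|\le C$, so $|\eta(t)|\ge(|\eta(0)|^{-1}+C|t|)^{-1}$. Then $\theta'$ has constant sign and is not integrable. This contradicts $|\theta|\le\delta$, and proves the claim.

**Step 3: conclusion.** Now (11) bounds $\int_\Omega D$, $\int_{\Omega^c}|u-1|^2$ and $|\Omega^c|$. By (5), $\|u\|_\infty\le C_M$, and hence $\|e\|_\infty\le C_M$. On $\Omega$ we have $e^4\le C_M(D+|\nabla_yu|^2)$. Thus $\|e\|_4\le C_M$. ∎

## 5. Proof of Theorem 3

By Proposition 6, it remains to bound $\|e\|_2$.

Since $\|u\|_\infty\le C_M$, we have $|V(s)|\le C_M\eta^2$ and $|H|\le C_Me^2$. Hence (3) and Proposition 6 give
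$$
\|e\|_2\le C_M(1+\|\eta\|_2),\qquad\|H\|_2\le C_M\|e\|_4^2\le C_M. \tag{13}
$$

Write $\xi=(\xi_1,\xi')$. By (4), $\widehat\eta=\sum m^c_{ab}\widehat H_{ab}$, where
$$
m^c_{ab}=\frac{\xi_a\xi_b}{|\xi|^4+2|\xi|^2-c^2\xi_1^2},\qquad|m^c_{ab}|\le K(\xi):=\frac{|\xi|^2}{|\xi|^4+2|\xi'|^2}.
$$
For $a,b\ge2$ we also have $|m^c_{ab}|\le\frac12$.

The kernel satisfies $K\le|\xi|^{-2}$ and $K\le\frac12+\xi_1^2/(\xi_1^4+|\xi'|^2)$. For $p\ge1$, scaling gives
$$
\int_{\mathbb R}\Big(\frac{\xi_1^2}{\xi_1^4+|\xi'|^2}\Big)^pd\xi_1=C_p|\xi'|^{\frac12-p}.
$$
Thus $K\in L^p_{\rm loc}$ for $1\le p<N-\frac12$. For these $p$,
$$
\kappa_p(\rho):=\|K\|_{L^p(|\xi|<\rho)}\to0\qquad\text{as }\rho\to0. \tag{14}
$$
We split the frequencies at $|\xi|=\rho<1$.

**Case (I).** Here (14) holds for $p=3$. Plancherel's theorem, Hölder's inequality and the Hausdorff–Young inequality give
$$
\|\eta\|_2\le C\kappa_3(\rho)\|H\|_{6/5}+C\rho^{-2}\|H\|_2 .
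$$
By Proposition 6, $\|H\|_{6/5}\le C_M\|e\|_2\|e\|_3\le C_M\|e\|_2$.

**Case (II).** Here (14) holds for $p=2$. The multipliers with $a,b\ge2$ are bounded, so
$$
\|\eta\|_2\le C\kappa_2(\rho)\sum_b\|H_{1b}\|_1+C\rho^{-2}\|H\|_2 .
$$
For $b\ge2$ we have $\|H_{1b}\|_1\le4B^{1/2}\|e\|_2$.

For $H_{11}$ there is a cancellation. Since $F''(1)=3$, we have $sF(s)+V(s)-\eta=\eta^2+O(|\eta|^3)$. Hence, on $\Omega$,
$$
H_{11}=\frac{(\partial_1\eta)^2}{s}+4s\zeta^2+4c\,\zeta\eta-(2-c^2)\eta^2+O(|\eta|^3).
$$
It follows that $|H_{11}|\le C(D+D^{1/2}|\eta|)$ on $\Omega$. On $\Omega^c$ we use $|H|\le C_M$ and $|\Omega^c|\le C_M$. Altogether, $\sum_b\|H_{1b}\|_1\le C_M(1+\|e\|_2)$.

**Conclusion.** In both cases, (13) gives
$$
\|\eta\|_2\le C_M\,\kappa_p(\rho)\,(1+\|\eta\|_2)+C_M\rho^{-2},
$$
with $C_M$ independent of $\rho$ and $c$. Choose $\rho$ so that $C_M\kappa_p(\rho)\le\frac12$. Since $\|\eta\|_2$ is finite, we conclude that $\|\eta\|_2\le C_M$. By (13), $\|e\|_2\le C_M$. ∎

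## 6. Proof of Theorem 2

### Subsonic ground states

We may assume that $F$ is bounded. Indeed, otherwise $F\to-\infty$. Choose $s_1>1$ such that $F$ is nonincreasing and less than $-1$ on $[s_1,\infty)$. Modify $F$ beyond $s_1$ so that it is bounded, smooth and still nonincreasing there. By (6) and the maximum principle, every wave of speed $0\le c\le\sqrt2$ for either nonlinearity satisfies $|u|^2<s_1$. The two nonlinearities therefore have the same waves, with the same actions.

We use the following result of Mariş [M2], in the form recorded in [CM, Theorem 3]. The sign convention there differs from ours by complex conjugation.

> Let $N\ge3$ and $0<c<\sqrt2$, and let $F$ be bounded and satisfy (F). Then (1) has a nonconstant finite-energy solution that minimizes $S_c$ among all nonconstant finite-energy functions $v$ with $S_c(v)=\frac2{N-1}B(v)$. It is axially symmetric after a translation [M2, Theorem 1.1].

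For $N=3$ the solution is a dilate in $y$ of a minimizer. It is again a minimizer, because this dilation preserves both the constraint and $B$.

The solution lies in a constant plus $L^{2N/(N-2)}$ and solves a linear elliptic equation with bounded coefficients. It is therefore bounded, and then smooth, so it is a wave. By (3) it is a ground state. Consequently, all ground states of speed $c$ have the same value $\beta(c)$ of $B$, and $\beta(c)$ is the minimum of $B$ under the constraint.

### Upper bounds for $\beta$

Let $v$ be a nonconstant wave or its reflection in $x_1$. For $t>0$, the function $v(x_1/t,y)$ satisfies the constraint at speed $c$ exactly when
$$
q_c(t):=\frac{A(v)}t+t\int V(|v|^2)+\frac{N-3}{N-1}\,tB(v)-cP(v)=0 .
$$
In that case $\beta(c)\le tB(v)$.

First take a ground state $v$ of speed $1$, reflected if necessary so that $P(v)\ge0$. For $c\ge1$ we have $q_c(1)\le0$, while $q_c(t)\to+\infty$ as $t\downarrow0$. Hence
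$$
\beta(c)\le\beta(1)\qquad(1\le c<\sqrt2). \tag{15}
$$

Next suppose that $v$ is a nonconstant sonic wave. By (3),
$$
q_{\sqrt2}(1)=0,\qquad q_{\sqrt2}'(1)=-\frac2{N-1}B(v)\neq0.
$$
So $q_c$ has a zero $t_c$ with $t_c\to1$ as $c\to\sqrt2$. Therefore
$$
\limsup_{c\uparrow\sqrt2}\beta(c)\le B(v)\qquad\text{for every nonconstant sonic wave }v. \tag{16}
$$

### Existence

By (3) and (15), Theorem 3 applies to $\psi_n$ for large $n$. Translate so that $|\psi_n(0)-1|\ge\varepsilon_0>0$. By elliptic estimates, a subsequence converges in $C^\infty_{\rm loc}$ to a bounded solution $u_*$ of (1) with $c=\sqrt2$.

Theorem 3, Sobolev's inequality and Fatou's lemma give
$$
\nabla u_*\in L^2,\qquad1-|u_*|^2\in L^2,\qquad u_*-1\in L^{2N/(N-2)}.
$$
Since $u_*(0)\ne1$, the function $u_*$ is a nonconstant sonic wave.

Moreover, $B(u_*)\le\liminf\beta(c_n)$. By (16) and (3), $u_*$ is a ground state. Taking $v=u_*$ in (16) gives
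$$
B(\psi_n)\to B(u_*). \tag{17}
$$

### Strong convergence

Suppose that $\psi_n$ does not converge uniformly to $u_*$. Then, along a subsequence, there are points $x_n$ with $|x_n|\to\infty$ and $|\psi_n(x_n)-1|\ge\varepsilon>0$. As above, a subsequence of $\psi_n(x_n+\cdot)$ converges locally to a nonconstant wave $v$. This forces $\lim B(\psi_n)\ge B(u_*)+B(v)$, contradicting (17).

So $\psi_n\to u_*$ uniformly. By the uniform $C^2$ bounds, the gradients also converge uniformly.

Let $\eta_n,H_n$ and $\eta_*,H_*$ be the quantities associated with $\psi_n$ and $u_*$. The tensors $H_n$ are bounded in $L^1$ and converge uniformly to $H_*$, so they converge in $L^2$. On $\{|\xi|\ge\rho\}$ the multipliers $m^{c_n}_{ab}$ are bounded and converge uniformly. Hence $\widehat\eta_n\to\widehat\eta_*$ in $L^2(|\xi|\ge\rho)$.

On $\{|\xi|<\rho\}$, both $|\widehat\eta_n|$ and $|\widehat\eta_*|$ are bounded by a fixed multiple of $K$. By (14) with $p=2$, we conclude that $\eta_n\to\eta_*$ in $L^2$.

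It follows that $\int V(|\psi_n|^2)\to\int V(|u_*|^2)$. By (3) and (17), $\|\nabla\psi_n\|_2\to\|\nabla u_*\|_2$. Together with weak convergence, this gives $\nabla\psi_n\to\nabla u_*$ in $L^2$. ∎

## 7. Proof of Theorem 1

Apply Theorem 2 with $F(s)=1-s$ to axially symmetric ground states $\psi_n$, and let $u=u_*$.

**Symmetry.** After the translations, let $\{y=y_n\}$ be the axis of $\psi_n$. Then $|\psi_n(0,2y_n)-1|=|\psi_n(0)-1|\ge\varepsilon_0$. Uniform convergence forces $y_n$ to be bounded. Hence $u$ is axially symmetric about a limiting axis.

**Square integrability.** By (6),
$$
\Delta(\Theta(u))=\tfrac1{\sqrt2}\,\partial_1\eta-\operatorname{div}R.
$$
Consider
$$
\mu(\xi)=-i|\xi|^{-2}\big(\xi_1\widehat\eta/\sqrt2-\xi\cdot\widehat R\big).
$$
It is square integrable on $\{|\xi|\ge1\}$, because $\eta,R\in L^2$. Since $H,R\in L^1$, it is bounded by a constant multiple of
$$
\frac{|\xi_1|}{\xi_1^4+|\xi'|^2}+\frac1{|\xi|}.
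$$
The square of the first term has $\xi_1$-integral $C|\xi'|^{-5/2}$, which is locally integrable on $\mathbb R^{N-1}$ for $N\ge4$. Thus $\mu\in L^2$.

The inverse Fourier transform of $\mu$ differs from $\Theta(u)$ by a harmonic function in $L^2+L^{2N/(N-2)}$, which must vanish. So $\Theta(u)\in L^2$. Near infinity $|u-1|\le C(|\eta|+|\Theta(u)|)$, and therefore $u-1\in H^1$.

**The set of speeds.** Complex conjugation changes $c$ to $-c$. Waves exist for $0<c<\sqrt2$ by [M2], and for $c=\sqrt2$ by the above. They are constant for $c>\sqrt2$ by [G1]. For $c=0$, (3) gives $E=\frac2{N-1}B\le\frac23E$, so $E=0$. ∎

**Remark.** Theorem 1 is compatible with the conditional nonexistence result of [M1], which is summarized there as excluding sonic waves of "finite momentum". That result requires integrability of an unrenormalized density, $\eta$ or $j_1$. Neither is integrable for a nonconstant sonic GP wave.

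Indeed, $\widehat H_{11}(0)=\int4|\partial_1u|^2+\eta^2>0$. By (4), $\widehat\eta$ is continuous away from the origin and $\widehat\eta(\xi_1,0)\sim\widehat H_{11}(0)\,\xi_1^{-2}$, so $\widehat\eta$ is unbounded. By (6), $\sqrt2\,\widehat{j_1}-(1+|\xi|^2/2)\widehat\eta$ is bounded, so $\widehat{j_1}$ is unbounded too. The renormalized momentum $P(u)$ is finite.
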